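\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}

\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title[Simple modules of modular Yangians]{The finite dimensional simple modules of modular Yangians}
\author{Claude}
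\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be the Yangian of any finite type over an algebraically closed field of characteristic $p>3$, with $p\nmid n+1$ in type $A_n$. We classify all finite dimensional simple $Y$-modules, with arbitrary central character. They correspond to pairs $(g,\psi)$, where $g$ is a rational loop in the adjoint group and $\psi$ is a tuple of rational functions whose norms record the singularities of $g$. The dimension of each module is an explicit power of $p$ times that of a highest weight module of a shifted Yangian. In particular, the Yangian analogue of the Kac--Weisfeiler conjecture holds, and its bound is attained for every rational loop.
\end{abstract}

\maketitle

\section{Introduction}

The simple modules of a reductive Lie algebra in characteristic $p$ are sorted by their $p$-characters, and the restricted modules lie over a single one of them. Weisfeiler and Kac \cite{WK} conjectured that a module whose $p$-character has an orbit of dimension $2\delta$ has dimension divisible by $p^\delta$. Under the standard hypotheses this was proved by Premet \cite{Pre}, and Premet and Topley \cite{PT} showed that the dimension $p^\delta$ always occurs. Much less is known for quantum groups of loop type. For quantum affine algebras at roots of unity, Tarasov \cite{Tar} described the generic polynomial representations in type $A$. Beck and Kac \cite{BK} found the central characters of finite dimensional modules and classified the diagonal modules, but left the general classification open even in rank one. For Yangians in characteristic $p$, Brundan and Topley \cite{BT} computed the center in type $A$. The finite dimensional simple modules of the \emph{restricted} Yangian were classified by Chang, Hu and Topley \cite{CHT} for $\mathfrak{gl}_2$, and by Chang, Hu and Hu \cite{CHH2} in the classical types. In this paper we classify the finite dimensional simple modules of the whole modular Yangian, for every central character and in every finite type.

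Let $\kk$ be an algebraically closed field of characteristic $p$, let $G$ be a simple adjoint group over $\kk$ with Cartan matrix $(a_{ij})_{i,j\in I}$, and let $Y$ be its Yangian in Drinfeld's presentation. We assume throughout that
\begin{equation}\label{eq:p}
p>3,\qquad\text{and }p\nmid n+1\text{ in type }A_n.
\end{equation}
A \emph{rational loop} is an element $g\in G(\kk(t))$ with $g(\infty)=1$. At each $c\in\kk$ there is a unique dominant coweight $\lambda_c$ such that
\[
g\in G(\cO_c)\,(t-c)^{-\lambda_c}\,G(\cO_c),\qquad \cO_c=\kk[[t-c]].
\]
With $\rho$ the half sum of the positive roots, put
\begin{equation}\label{eq:invariants}
\pi_i(g)=\prod_{c\in\kk}(t-c)^{\langle\lambda_c,\alpha_i\rangle},
\qquad
\delta(g)=\sum_{c\in\kk}\langle\lambda_c,\rho\rangle .
\end{equation}
Let $\Psi(g)$ be the set of tuples $\psi=(\psi_i(u))_{i\in I}$ of ratios of monic polynomials satisfying
\begin{equation}\label{eq:Psi}
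\prod_{a\in\mathbb F_p}\psi_i(u+a)=\pi_i(g)\big|_{t=u^p-u}\qquad(i\in I).
\end{equation}
Our main result (Theorem~\ref{thm:main}) is a bijection $(g,\psi)\mapsto L(g,\psi)$,
\[
\left\{\begin{array}{c}\text{rational loops }g\\ \text{together with }\psi\in\Psi(g)\end{array}\right\}
\xrightarrow{\;\sim\;}
\left\{\begin{array}{c}\text{finite dimensional}\\ \text{simple }Y\text{-modules}\end{array}\right\}\Big/\simeq ,
\]
under which $g$ is the central character and
\begin{equation}\label{eq:dimension}
\dim L(g,\psi)=p^{\delta(g)}\dim L(\psi).
\end{equation}
Here $L(\psi)$ is the graded simple module of highest weight $\psi$ over a dominantly shifted Yangian.

It follows that the simple modules over \emph{every} rational loop are parametrized by tuples of $p$-reduced Drinfeld polynomials (Corollary~\ref{cor:polynomials}). The classification in \cite[Theorem~7.7]{CHH2} is the case $g=1$ in the classical types. Over $\mathbb C$, the rational loops with prescribed coweights $\lambda_c$ form a symplectic leaf of dimension $2\delta(g)$, see \cite{Sha,EP}. Thus \eqref{eq:dimension} contains the Yangian analogues of the theorems of Premet and of Premet--Topley, and it also counts the modules of minimal dimension (Corollary~\ref{cor:KW}). We do not give a closed formula for $\dim L(\psi)$. Formula \eqref{eq:dimension} reduces the dimension problem for all central characters to this highest weight problem.

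The proof has three steps. We use the Cartan series $A_i(u)$ of Gerasimov, Kharchev, Lebedev and Oblezin \cite{GKLO}, which can be normalized to act on a simple module as polynomials. First we show that a root of $A_i(u)$ in general position splits off a tensor factor of dimension $p$, leaving a module over a Yangian with a different shift (Proposition~\ref{prop:split}). Next we identify the center of $Y$, equivariantly for $G$, with the functions on the first congruence subgroup of $G(\kk[[t^{-1}]])$ (Theorem~\ref{thm:center}). Finally, we move an arbitrary rational loop to a position in which $\delta(g)$ roots split off, and we show that the remaining factor is a highest weight module. Conjugation by $G$ does not suffice here, since $g$ may be a function of $t^p$. We combine it with twists of the kind considered in \cite[Proposition~2.4]{CHH2} and \cite{Zha}. A connectedness argument shows that the resulting highest weight does not depend on the choices.

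Several of these tools have precedents. Norms of quantum minors and separation of variables are used for generic modules in \cite{Tar}. Our splitting formula is a Drinfeld tensor product (cf.\ \cite{GTL}) with the simplest difference operator representation of \cite{GKLO,BFN}. A related passage between neighboring shifted Yangians in characteristic zero is due to Kamnitzer, Pham and Weekes \cite{KPW}. Central elements and PBW bases in classical types are found in \cite{BT,CHH1,CHH2}, and a similar description of a large central subalgebra for quantized Coulomb branches is due to Lonergan \cite{Lon}. Since we need these facts in all types and in a precise form, we include proofs.

Section~\ref{sec:prelim} sets up the Yangian, the action of $G$ and the series $A_i(u)$. Section~\ref{sec:modules} constructs the modules $L(\psi)$ and proves the splitting result. Section~\ref{sec:loops} concerns the geometry of rational loops, and Section~\ref{sec:center} the center. The classification and its consequences are in Section~\ref{sec:classification}.

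\section{Preliminaries}\label{sec:prelim}

\subsection{Shifted Yangians}

We have $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. Let $d_i\in\{1,2,3\}$ be the symmetrizing integers, and put $b_{ij}=d_ia_{ij}/2$. By \eqref{eq:p}, the Cartan matrix is invertible modulo $p$ and $\fg=\operatorname{Lie}G$ is simple. Let $E_i,F_i$ be Chevalley generators, and let $(\,,)$ be the invariant form with $(E_i,F_i)=d_i^{-1}$. We write $B^\pm=TU^\pm$ for the Borel subgroups, $\mathfrak n^\pm=\operatorname{Lie}U^\pm$, and $\bx_i^\pm(a)\in U^\pm$ for the simple root elements.

Put $t=\wp(u)=u^p-u$. We say that $a\in\kk$ \emph{lies over} $\wp(a)$. Rational functions are expanded at infinity, and a Laurent series is \emph{monic} if its leading coefficient is $1$. The \emph{norm} of a series $\phi(u)$ with commuting coefficients is
\[
N\phi=\prod_{a\in\mathbb F_p}\phi(u+a).
\]
It is invariant under $u\mapsto u+1$, and we regard it as a series in $t^{-1}$.

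For $\mu\in\mathbb Z^I$, the shifted Yangian $Y_\mu$ (cf.\ \cite{BFN,HZ}) is the $\kk$-algebra generated by the coefficients of
\[
x_i^\pm(u)=\sum_{r\geq0}x^\pm_{i,r}u^{-r-1},\qquad
h_i(u)=u^{\mu_i}\Bigl(1+\sum_{r\geq0}h_{i,r}u^{-r-1}\Bigr).
\]
We also write $e_i=x_i^+$ and $f_i=x_i^-$. For $\phi\in\kk[z]$, define $x_i^\pm[\phi]$ by linearity from $x_i^\pm[z^r]=x^\pm_{i,r}$. The relations say that the $h_{i,r}$ commute and that, for all $\phi,\chi\in\kk[z]$,
\begin{gather}
h_i(u)\,x_j^\pm[(u-z\mp b_{ij})\phi]=x_j^\pm[(u-z\pm b_{ij})\phi]\,h_i(u),\label{eq:hx}\\
\bigl[e_i[\phi],f_j[\chi]\bigr]=\delta_{ij}d_i\,[u^{-1}]\bigl(\phi(u)\chi(u)h_i(u)\bigr),\label{eq:ef}\\
\begin{split}
&x_i^\pm[z\phi]x_j^\pm[\chi]-x_i^\pm[\phi]x_j^\pm[(z\pm b_{ij})\chi]\\
&\qquad=x_j^\pm[\chi]x_i^\pm[z\phi]-x_j^\pm[(z\mp b_{ij})\chi]x_i^\pm[\phi],
\end{split}\label{eq:xx}\\
(\ad x_i^\pm[\phi])^{1-a_{ij}}\,x_j^\pm[\chi]=0\qquad(i\ne j).\label{eq:serre}
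\end{gather}
Here $[u^{-1}]$ extracts a coefficient. The Yangian is $Y=Y_0$. Our generators are $d_i$ times those of \cite{CHH2}, and \eqref{eq:serre} is equivalent to the usual Serre relations by polarization. Let $Y^>,Y^<\subset Y$ be generated by the $e_{i,r}$ and by the $f_{i,r}$. There is an anti-involution $\tau$ of $Y_\mu$ exchanging $e_{i,r}$ with $f_{i,r}$ and fixing $h_{i,r}$. For $\tilde h_i=h_{i,1}-\frac12h_{i,0}^2$, relation \eqref{eq:hx} gives
\begin{equation}\label{eq:shift}
\bigl[\tilde h_i,x_j^\pm[\phi]\bigr]=\pm2b_{ij}\,x_j^\pm[z\phi].
\end{equation}

\subsection{The PBW theorem and the action of $G$}

Let $R=\mathbb Z_{(p)}$, and let $\fg_R$ be the Chevalley form. Let $\fL$ be the Lie algebra over $R$ with generators $X^\pm_{i,r},H_{i,r}$, subject to the Serre relations \eqref{eq:serre} and
\begin{gather*}
[H_{i,r},H_{j,s}]=0,\qquad [H_{i,r},X^\pm_{j,s}]=\pm a_{ij}X^\pm_{j,r+s},\\
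[X^+_{i,r},X^-_{j,s}]=\delta_{ij}H_{i,r+s},\qquad
[X^\pm_{i,r+1},X^\pm_{j,s}]=[X^\pm_{i,r},X^\pm_{j,s+1}].
\end{gather*}

\begin{lemma}\label{lem:lie}
The natural surjection $\fL\to\fg_R[z]$ is an isomorphism.
\end{lemma}

\begin{proof}
The algebra $\fL$ is graded by the root lattice. It is the sum of the subalgebras generated by the $X^-$, the $H$ and the $X^+$, so $\fL_\gamma=0$ if $\gamma$ has coefficients of both signs. Fix $i$ and put $\partial=\ad X^+_{i,0}$. The bracket $[X^+_{i,r},X^+_{i,s}]$ depends only on $r+s$, hence vanishes. Therefore, for $j\ne i$, the space $\fL_{\alpha_j+n\alpha_i}$ is spanned by the $\partial^nX^+_{j,r}$, and it is zero for $n>-a_{ij}$. Thus the subspaces
\begin{equation}\label{eq:strings}
\bigoplus_n\fL_{n\alpha_i},\qquad\bigoplus_n\fL_{\pm\alpha_j+n\alpha_i}
\end{equation}
embed in $\fg_R[z]$.

We claim that sending each generator $X$ to $\sum_{n\leq3}a^n\partial^nX/n!$ defines a homomorphism $\fL\to\fL[a]$. Suppose this is known for $i$. By symmetry the same holds for $\ad X^-_{i,0}$. The resulting endomorphisms preserve the subspaces \eqref{eq:strings}, which contain the generators, and act on them as $\bx_i^\pm(a)$ does in $\fg_R[z]$. So they are automorphisms, and the lift of $\bx_i^+(1)\bx_i^-(-1)\bx_i^+(1)$ maps each $\fL_\gamma$ onto $\fL_{s_i\gamma}$.

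The claim holds modulo $a^5$, since $\partial$ is a derivation and $4!\in R^\times$. For $n\geq5$, the coefficient of $a^n$ in the image of a relation of weight $\gamma$ lies in $\fL_{\gamma+n\alpha_i}$. By the first paragraph this space is zero, unless the relation involves only the $X^+$. The image of such a relation has degree in $a$ at most the sum of $-a_{ij}$ over its letters $j\ne i$. Inspection of the Dynkin diagrams shows that this sum is at most $4$, except in type $G_2$ when $\alpha_i$ is short and the other letter $j$ occurs twice.

In that case it suffices to show that $\fL_{2\alpha_j+n\alpha_i}=0$ for $n\geq4$. The claim is known for $j$, so $\fL_{2\alpha_j+2\alpha_i}\simeq\fL_{2\alpha_i}=0$. Put $c_{kl}=[\partial^kX^+_{j,r},\partial^lX^+_{j,s}]$. Applying $\partial^2$ to $c_{20}=c_{11}=c_{02}=0$ gives
\[
2c_{31}+c_{22}=c_{31}+2c_{22}+c_{13}=c_{22}+2c_{13}=0 .
\]
This system has determinant $4$, so $c_{31}=c_{22}=c_{13}=0$. Applying $\partial$ gives $c_{32}=c_{23}=c_{33}=0$. These brackets span the spaces in question, and the claim follows.

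Every element of the root lattice is conjugate under the Weyl group to a multiple of a simple root or to an element with coefficients of both signs. Hence the surjection is injective on every $\fL_\gamma$.
\end{proof}

The loop filtration of $Y$ puts $x^\pm_{i,r}$ and $h_{i,r}$ in degree $r$.

\begin{proposition}\label{prop:pbw}
One has $\gr Y=U(\fg[z])$ and $\gr Y^>=U(\mathfrak n^+[z])$, where $e_{i,r},f_{i,r}$ have symbols $d_iE_iz^r,d_iF_iz^r$. The group $G$ acts rationally on $Y$ by filtered automorphisms, inducing the adjoint action on $\gr Y$. The element $\bx_i^\pm(a)$ acts as the reduction of $\exp(ad_i^{-1}\ad x^\pm_{i,0})$, and $U^+$ preserves $Y^>$.
\end{proposition}

\begin{proof}
Define $Y_R$ by the same relations over $R$. By Lemma~\ref{lem:lie}, $\gr Y_R$ is a quotient of $U(\fg_R[z])$, so the PBW monomials span $Y_R$. They form a basis of the complex Yangian $Y_{\mathbb C}$, and the positive ones form a basis of $Y^>_{\mathbb C}$ \cite{Lev}. Hence they form a basis of $Y_R$ compatible with the filtration, and the positive ones form a basis of $Y_R^>=Y_R\cap Y_{\mathbb C}^>$. The first assertion follows, since $Y=\kk\otimes_RY_R$.

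By \eqref{eq:shift}, the $x^\pm_{j,0}$ and $\tilde h_j$ generate $Y_R$. They are killed by $(\ad e_{i,0})^4$, in view of \eqref{eq:serre}, \eqref{eq:shift} and $[e_{i,1},e_{i,0}]=d_ie_{i,0}^2$. The same holds for $f_{i,0}$. So $Y_{\mathbb C}$ is a locally finite $\fg_{\mathbb C}$-module, and by the Leibniz rule $Y_R$ is stable under all divided powers of $\ad x^\pm_{i,0}$. It is thus a union of admissible lattices, with weights in the root lattice. Chevalley's construction gives the action of $G$ with the stated properties.
\end{proof}

\subsection{The series $A_i(u)$}

For a tuple $A=(A_j)$ of monic series with commuting coefficients, put
\[
\Pi_i(A)=\frac{\prod_{j\ne i}\prod_{l=0}^{-a_{ji}-1}A_j(u-b_{ij}-ld_j)}{A_i(u)A_i(u+d_i)},
\qquad\text{so that}\qquad
N\Pi_i(A)=\prod_j(NA_j)^{-a_{ji}}.
\]
The map $\Pi$ is an automorphism of the group of tuples of series $1+O(u^{-1})$, because it acts by the invertible matrix $(-a_{ji})$ on each step of the $u^{-1}$-adic filtration. Following \cite{GKLO}, define $A_i^0(u)=1+O(u^{-1})$ by $u^{-\mu_i}h_i=\Pi_i(A^0)$. In this subsection $A_i$ denotes $A_i^0$ times any monic scalar series.

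If a tuple has the entry $(u-z-d_j)/(u-z)$ in place $j$ and $1$ elsewhere, then $\Pi_i$ sends it to $(u-z+b_{ij})/(u-z-b_{ij})$. Hence \eqref{eq:hx} is equivalent to
\begin{equation}\label{eq:Ax}
\begin{aligned}
A_i(u)\,e_j[(u-z)\phi]&=e_j[(u-z-\delta_{ij}d_i)\phi]\,A_i(u),\\
f_j[(u-z)\phi]\,A_i(u)&=A_i(u)\,f_j[(u-z-\delta_{ij}d_i)\phi].
\end{aligned}
\end{equation}
Put $\partial_i=d_i^{-1}\ad e_{i,0}$ and $B_i(u)=e_i(u)A_i(u)$. Taking $\phi=\chi=(u-z)^{-1}$ in \eqref{eq:xx} gives $\partial_ie_i(u)=-e_i(u)^2$. Taking $\phi=(u-z)^{-1}$ and $\phi=(u-z)^{-1}(u-z-d_i)^{-1}$ in \eqref{eq:Ax}, we then obtain
\begin{equation}\label{eq:AB}
\partial_iA_j=\delta_{ij}B_i,\qquad \partial_iB_i=0,\qquad B_i(u)=A_i(u)e_i(u-d_i).
\end{equation}
For $A^0$ these identities hold over $R$. Therefore, in $Y$, the element $\bx_i^+(a)$ sends $A_j$ to $A_j+\delta_{ij}aB_i$ and fixes $B_i$.

\begin{lemma}\label{lem:central}
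In $Y$, each of $NA_i$, $Nh_i$, $e_i(u)^p$, $f_i(u)^p$ is a series in $t^{-1}$ with central coefficients. The element $\bx_i^\pm(a)$ fixes $x_i^\pm(u)^pNA_i$, and
\[
\bx_i^\pm(a)(NA_j)=\bigl(1\pm\delta_{ij}a^px_i^\pm(u)^p\bigr)NA_j .
\]
\end{lemma}

\begin{proof}
The function $(u-z-d_i)/(u-z)$ has norm $1$. So $NA_i$ is central by \eqref{eq:Ax}, and hence so is $Nh_i$. Then $\bx_i^+(a)(NA_i)=N(A_i+aB_i)$ is a central series in $t^{-1}$ for every $a$. Its coefficient of $a^n$ has eigenvalue $2d_in$ under $\ad h_{i,0}$, so it vanishes for $0<n<p$. By \eqref{eq:AB}, the coefficient of $a^p$ is
\[
B_i(u)B_i(u-d_i)\cdots B_i(u-(p-1)d_i)=e_i(u)^pNA_i .
\]
This proves the assertions for $e_i$. For $f_i$, use $\bx_i^-(a)=\tau\,\bx_i^+(-a)\,\tau$.
\end{proof}

\section{Finite dimensional modules of shifted Yangians}\label{sec:modules}

From now on all modules, except Verma modules, are finite dimensional. If no algebra is named, a module is a module over some $Y_\mu$.

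\subsection{Currents and truncations}

A \emph{current} on a finite dimensional space $M$ is a rational function $x(u)$ with values in $\End M$ that vanishes at infinity. Let $x[\phi]$ be the sum of the residues of $x(u)\phi(u)$ at the poles of $x$. This makes sense when $\phi$ is any collection of regular germs at these poles. For $\Sigma\subset\kk$, let $x^\Sigma$ be the sum of the principal parts of $x$ at the points over $\Sigma$.

On a module $M$, the kernel of $\phi\mapsto x_i^\pm[\phi]$ is a nonzero ideal of $\kk[z]$, by \eqref{eq:shift}. So $x_i^\pm(u)$ is a current, and the two meanings of $x_i^\pm[\phi]$ agree. By \eqref{eq:ef}, $h_i(u)$ is rational, and its finite poles are poles of both $e_i$ and $f_i$. By polynomial interpolation the defining relations remain valid for collections of germs, with $[u^{-1}]$ in \eqref{eq:ef} read as the sum of the residues at the finite poles of $h_i$.

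We use two kinds of twists. Let $\phi$ be a rational function that is regular and nonzero at the poles of all $x_i^\pm$. The substitution
\[
e_i[\chi]\mapsto e_i[\phi\chi],\qquad f_i[\chi]\mapsto f_i[\phi^{-1}\chi],\qquad h_i\mapsto h_i
\]
defines a new module $M^\phi$. If $M$ is a $Y$-module and $\sigma\in G$, let $M^\sigma$ be its pullback along $\sigma$. Both operations are invertible and preserve simplicity.

Let $\kappa=(\kappa_i)$ be a tuple of monic rational functions. We call $M$ \emph{$\kappa$-truncated} if there are monic polynomials $A_i(u)\in(\End M)[u]$, with commuting coefficients, such that
\[
h_i=\kappa_i\,\Pi_i(A)\qquad(i\in I).
\]
The $A_i$ are then unique, and each is $A_i^0$ times a scalar series. If $M$ is simple, then $NA_i$ is a scalar polynomial in $t$, by \eqref{eq:Ax} and Schur's lemma.

\begin{lemma}\label{lem:truncation}
Every simple module $M$ is $\kappa$-truncated for some $\kappa$. For any such $\kappa$, the poles of $e_i$ and $f_i$ lie over zeros of $NA_i$, and the twists $M^\phi$ and $M^\sigma$ are $\kappa$-truncated.
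\end{lemma}

\begin{proof}
View \eqref{eq:Ax}, together with commutation with all $h_{j,r}$, as a system of linear equations over $\kk(u)$ for an unknown matrix $A_i$. Any solution over $\kk((u^{-1}))$ is $A_i^0$ times a matrix commuting with the image of $Y_\mu$, and this image is $\End M$. So the solutions form a line, which must be defined over $\kk(u)$. Hence some scalar multiple $A_i$ of $A_i^0$ is a monic polynomial. Then $\kappa_i=h_i/\Pi_i(A)$ is scalar and rational.

The series $B_i=\partial_iA_i$ is a polynomial, and $e_i=B_iA_i^{-1}$. The inverse of $A_i$ is a polynomial divided by $NA_i$. This locates the poles of $e_i$, and $f_i$ is treated in the same way. The twist by $\phi$ does not change the $h_i$. The twist by $\bx_i^+(a)$ replaces $A_j$ by the monic polynomial $A_j+\delta_{ij}aB_i$, and the case of $\bx_i^-(a)$ is symmetric. These elements generate $G$.
\end{proof}

\subsection{Diagonal modules}

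A family of currents is \emph{nilpotent} if all sufficiently long products of their coefficients vanish. Borrowing a term from \cite{BK}, we call a module \emph{diagonal} if both $(e_i)_{i\in I}$ and $(f_i)_{i\in I}$ are nilpotent. A \emph{highest vector} of weight $\psi$ is a vector $v\ne0$ with $e_i(u)v=0$ and $h_i(u)v=\psi_i(u)v$ for all $i$.

A monic polynomial is \emph{$p$-reduced} if it has no factor $u^p-u-c$. We use the following consequence of Hilbert's Theorem~90 \cite[Lemma~7.6]{CHH2}: for $d\in\mathbb F_p^\times$, the map
\begin{equation}\label{eq:hilbert}
D(u)\longmapsto D(u+d)/D(u)
\end{equation}
is a bijection from $p$-reduced polynomials to monic rational functions of norm $1$.

\begin{proposition}\label{prop:diagonal}
A simple diagonal module has a highest vector, unique up to a scalar, and is determined by its weight $\psi$. We denote it by $L(\psi)$. It exists whenever the $\psi_i$ are monic rational functions whose norms are polynomials. It has dimension one if and only if all $\psi_i$ are polynomials.
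\end{proposition}

\begin{proof}
Let $L$ be simple and diagonal. The common kernel of the $e_i$ is nonzero and stable under the $h_i$, so it contains a highest vector. Thus $L$ is a quotient of the Verma module $V$ of some weight $\psi$. This module is graded by the length of words in the $f_{i,r}$, and $V=\kk v\oplus V_{>0}$. By nilpotence, the image $\sum f_{i,r}L$ of $V_{>0}$ is not all of $L$. So the kernel of $V\to L$ lies in $V_{>0}$. It is therefore the largest submodule $K$ contained in $V_{>0}$, which is graded. The vectors of positive degree in $L=V/K$ killed by all $e_i$ generate a proper submodule, so they are zero. This proves the first assertion.

For existence, choose monic polynomials $Q_i$ with $NQ_i=N\psi_i$, and use \eqref{eq:hilbert} to write $\psi_i=Q_i\psi_i'$ with $\psi_i'=D_i(u+d_i)/D_i(u)$. Form $V$ and $K$ for $Y$ and the weight $\psi'$. Then $V\ne0$ by Proposition~\ref{prop:pbw}. The dimension of $V/K$ is the rank of the matrix whose entries are the coefficients of $v$ in $x^+x^-v$, where $x^\pm$ runs over the words in the $x^\pm_{i,r}$. These entries are universal polynomials over $R$ in the coefficients of $\psi'$.

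As in \cite[Section~6]{CHH2}, lift the $D_i$ to monic polynomials over the Witt vectors of $\kk$, and embed the field generated by their coefficients in $\mathbb C$. The rank of the lifted matrix is the dimension of the simple $Y_{\mathbb C}$-module with these Drinfeld polynomials, which is finite \cite{D}. Rank does not increase under reduction, so $V/K$ is finite dimensional. The substitution $e_i[\chi]\mapsto e_i[Q_i\chi]$, $h_i\mapsto Q_ih_i$ makes it a diagonal module over a shifted Yangian, generated by a highest vector of weight $\psi$. Any simple quotient is $L(\psi)$.

If the $\psi_i$ are polynomials, then $e_i=f_i=0$, $h_i=\psi_i$ is a module of dimension one. Conversely, $e_i=f_i=0$ on any module of dimension one, and then \eqref{eq:ef} shows that the $h_i$ are polynomials.
\end{proof}

\subsection{Splitting off a root}

\begin{lemma}\label{lem:local}
Let $A=A'A''$, where $A',A''\in(\End M)[u]$ are monic and all their coefficients commute. Suppose that every root of $\det A'$, and no root of $\det A''$, lies over $c$. Let $x$ be a current, and put $x'=x^{\{c\}}$, $x''=x-x'$. Assume that for some $a,a'\in\mathbb F_p$ and all $\phi$,
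\[
A(u)\,x[(u-z-a)\phi]=x[(u-z-a')\phi]\,A(u).
\]
Then $A''$ commutes with $x'$, $A'$ commutes with $x''$, and the same relation holds for the pairs $(A',x')$ and $(A'',x'')$.
\end{lemma}

\begin{proof}
The relation holds for $(A,x')$, as one sees by taking germs supported over $c$. Left and right multiplication by the coefficients of $A'$ and $A''$, and multiplication of $\phi$ by $z$, are commuting operators on currents. Let $\mathcal R$ be the finite dimensional commutative algebra through which they act on the cyclic module generated by $x'$. With subscripts for left and right multiplication, we have in $\mathcal R[u]$
\[
\bigl((u-z-a)A'_{\mathrm l}\bigr)\,A''_{\mathrm l}=\bigl((u-z-a')A'_{\mathrm r}\bigr)\,A''_{\mathrm r}.
\]
In every residue field of $\mathcal R$, the first factor on each side has all its roots over $c$, and the second has none. By the uniqueness in Hensel's lemma, corresponding factors are equal. This proves the assertions about $x'$. The same argument applies to $x''$.
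\end{proof}

\begin{lemma}\label{lem:serre}
Suppose that operators $e_i,A_i$ $(i\in I)$ satisfy \eqref{eq:xx} and \eqref{eq:Ax}. Fix $l\ne j$ and $\phi$, and put $m=1-a_{lj}$, $b=b_{lj}$ and $S[\chi]=(\ad e_l[\phi])^me_j[\chi]$. Then
\[
A_l(u)\,S[(u-z-b)\chi]=S[(u-z-b-md_l)\chi]\,A_l(u).
\]
\end{lemma}

\begin{proof}
The substitution $e_l[\chi]\mapsto e_l[\phi\chi]$ preserves the hypotheses, so we may take $\phi=1$. We drop the index $l$ and put $y_n=\partial^ne_j$. The identities \eqref{eq:AB} use only our hypotheses. Apply \eqref{eq:xx} to the functions $(u-z)^{-1}$ and $\chi$, and multiply on the right by $A$, which commutes with $y_0$. This gives
\[
B\,y_0[(u-z-b)\chi]-y_0[(u-z+b)\chi]\,B=d\,y_1[\chi]A .
\]
Apply $\partial^{m-1}$. Since $(m-1)d=-2b$, the result is
\[
\bigl[B,y_{m-1}[(u-z-b)\chi]\bigr]=d\,y_m[\chi]A .
\]
Applying $\partial^m$ to $[A,y_0]=0$ gives $[A,y_m]=-m[B,y_{m-1}]$. Hence
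\[
\bigl[A,y_m[(u-z-b)\chi]\bigr]=-md\,y_m[\chi]A,
\]
which is the assertion.
\end{proof}

Fix $\kappa$, a vertex $i$, and a point $c$ over which no $\kappa_j$ has a zero or a pole. For $y\in\kk^\times$, let $W_{c,y}$ be a space of dimension $p$ with operators $w,\beta$ satisfying
\[
[w,\beta]=d_i\beta,\qquad\wp(w)=c,\qquad\beta^p=y .
\]
Thus $w$ is diagonal with $p$ distinct eigenvalues, and $\beta$ permutes its eigenlines cyclically. These relations are a presentation of $\End W_{c,y}$. Put
\[
\eta_i(u)=\frac1{u(u+d_i)},\qquad
\eta_j(u)=\prod_{l=0}^{-a_{ij}-1}(u-b_{ij}-ld_i)\quad(j\ne i).
\]
For every $j$ we have
\begin{equation}\label{eq:eta}
(u+b_{ij})\eta_j(u)=(u-b_{ij})\eta_j(u-d_i),\qquad N\eta_j=t^{-a_{ij}} .
\end{equation}
Expressions involving $w$ are evaluated on each eigenspace of $w$.

\begin{proposition}\label{prop:split}
Let $L$ be a simple $\kappa$-truncated module with $NA_j(c)\ne0$ for all $j$. The formulas
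\begin{equation}\label{eq:split}
\begin{aligned}
\widetilde A_j(u)&=(u-w)^{\delta_{ij}}A_j(u),\qquad \widetilde h_j(u)=\eta_j(u-w)h_j(u),\\
\widetilde e_j[\phi]&=\delta_{ij}\,\beta\phi(w)+e_j[\eta_j(z-w)\phi],\\
\widetilde f_j[\phi]&=-\delta_{ij}\,\phi(w)h_i(w)\beta^{-1}+f_j[\phi]
\end{aligned}
\end{equation}
make $W_{c,y}\otimes L$ a simple $\kappa$-truncated module. Conversely, let $M$ be a simple $\kappa$-truncated module on which $NA_i$ has a simple zero at $c$ and $NA_j(c)\ne0$ for $j\ne i$. Then $M$ arises in this way, from a unique $y$ and a unique $L$ up to isomorphism.
\end{proposition}

\begin{proof}
Write $d=d_i$, $b=b_{ij}$, $\bar z=z-w$ and $\gamma=-h_i(w)\beta^{-1}$. The currents of $L$ have no poles over $c$, and the $h_j$ are regular and invertible there, so the formulas make sense. The parts of the new currents over $c$ are $e'[\phi]=\beta\phi(w)$ and $f'[\phi]=\phi(w)\gamma$. The remaining parts are $e_j''[\phi]=e_j[\eta_j(\bar z)\phi]$ and $f_j$. Clearly $\widetilde h_j=\kappa_j\Pi_j(\widetilde A)$. Relation \eqref{eq:Ax} follows from the one in $L$ and from $(u-w)\beta=\beta(u-w-d)$.

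We check \eqref{eq:ef}. The currents $e'$ and $f_j$ commute. At $u=w$, relation \eqref{eq:hx} reads $h_i(w)e_j[(\bar z+b)\phi]=e_j[(\bar z-b)\phi]h_i(w)$. Together with \eqref{eq:eta}, this gives
\[
\gamma\,e_j[\eta_j(\bar z)\phi]=-h_i(w)\,e_j[\eta_j(\bar z-d)\phi]\,\beta^{-1}=e_j[\eta_j(\bar z)\phi]\,\gamma ,
\]
so $e_j''$ and $f'$ commute. Next,
\begin{equation}\label{eq:residue}
\bigl[e'[\phi],f'[\chi]\bigr]=(\phi\chi h_i)(w)-(\phi\chi h_i)(w-d),
\end{equation}
which is $d$ times the sum of the residues of $\phi\chi\widetilde h_i$ over $c$. The commutators of the $e_j''$ with the $f_j$ supply the other residues.

We check \eqref{eq:xx}. For $(e',e')$ and $(f',f')$ both sides vanish. For two currents with no poles over $c$, it follows from the relation in $L$. For $(f',f_j)$ it is \eqref{eq:hx} at $u=w$. For $(e',e_j'')$ it reads
\begin{equation}\label{eq:mixed}
\beta\,e_j[(\bar z+b)\eta_j(\bar z)\chi]\,\beta^{-1}=e_j[(\bar z+d-b)\eta_j(\bar z)\chi].
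\end{equation}
Conjugation by $\beta$ replaces $\bar z$ by $\bar z+d$. So by \eqref{eq:eta}, relation \eqref{eq:mixed} is equivalent to the statement that $\beta$ commutes with $e_j$.

Now consider $S[\chi]=(\ad\widetilde e_l[\phi])^m\widetilde e_j[\chi]$ with $m=1-a_{lj}$. Its terms not involving $e'$ sum to zero, by \eqref{eq:serre} in $L$. Thus $S=0$ if $i\notin\{j,l\}$. If $l=i$, then $S$ has no poles over $c$, so it commutes with $w$ by Lemmas~\ref{lem:serre} and~\ref{lem:local}. A term with $n$ factors $e'$ has eigenvalue $nd$ under $\ad w$, and $n\leq m<p$. Hence $S=0$. If $j=i$, then $S=S^{\{c\}}$, while $\det\widetilde A_l$ has no roots over $c$. The two lemmas, with $A'=1$, give $md_lS=0$. The Serre relations for the $\widetilde f_j$ follow by the same argument in the opposite algebra.

By Hensel's lemma, $w$ lies in the algebra generated by the coefficients of $\widetilde A_i$. Also $\beta=\widetilde e_i^{\,\{c\}}[1]$. So $w$, $\beta$ and the operators of $L$ can all be recovered inside the algebra generated by \eqref{eq:split}. Hence the module is simple, and it determines $y$ and $L$.

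For the converse, denote the operators on $M$ by $\widetilde A_j,\widetilde e_j,\widetilde f_j$. Hensel's lemma gives $\widetilde A_i=(u-w)A_i$ with $NA_i(c)$ invertible. Taking norms and putting $t=c$ shows that $\wp(w)=c$, so $w$ is diagonalizable. Put $A_j=\widetilde A_j$ for $j\ne i$, and $h_j=\kappa_j\Pi_j(A)$. For $j\ne i$, the currents $\widetilde e_j,\widetilde f_j$ have no poles over $c$. Since $\widetilde e_i\widetilde A_i$ and $\widetilde A_i\widetilde f_i$ are polynomials, the parts of $\widetilde e_i,\widetilde f_i$ over $c$ have the form $e'[\phi]=\beta\phi(w)$ and $f'[\phi]=\phi(w)\gamma$ for some operators $\beta,\gamma$.

By Lemma~\ref{lem:local}, we have $[w,\beta]=d\beta$ and $[w,\gamma]=-d\gamma$, the $A_j$ commute with $\beta$, and $w$ commutes with the remaining parts $e_j'',f_j$ of the currents. Relation \eqref{eq:ef} gives \eqref{eq:residue}, that is,
\[
\phi(w-d)\beta\gamma-\phi(w)\gamma\beta=(\phi h_i)(w)-(\phi h_i)(w-d)
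\]
for all $\phi$. Therefore $\gamma\beta=-h_i(w)$, and $\beta$ is invertible. Define $e_j[\phi]=e_j''[\phi/\eta_j(\bar z)]$. Then \eqref{eq:split} holds.

The operator $\beta$ commutes with $f_j$ by \eqref{eq:ef}, and with $e_j$ by \eqref{eq:mixed}. The operators $e_j,f_j,A_j$ satisfy \eqref{eq:Ax} by Lemma~\ref{lem:local}. They satisfy \eqref{eq:ef}--\eqref{eq:serre} by the relations in $M$, applied on each eigenspace of $w$ to germs that vanish over $c$. Finally, $\beta^p$ commutes with all these operators and with $w$, so it is a scalar $y\ne0$. Hence $M=W_{c,y}\otimes L$ for a module $L$, which is simple because $M$ is.
\end{proof}

\begin{corollary}\label{cor:split}
Let $\Sigma\subset\kk$ be a finite set over which all zeros and poles of the $\kappa_i$ lie, and let $C=\bigsqcup_{i\in I}C_i$ be a finite subset of $\kk\setminus\Sigma$. Consider pairs $(y,L)$, where $y\in(\kk^\times)^C$ and $L$ is a simple $\kappa$-truncated module on which all zeros of the $NA_i$ lie in $\Sigma$. There is a bijection $(y,L)\mapsto M(y,L)$ onto the simple $\kappa$-truncated modules on which, for each $i$, the zeros of $NA_i$ outside $\Sigma$ are simple and form the set $C_i$. The module $M=M(y,L)$ does not depend on $\kappa$ and has the following properties.
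\begin{enumerate}
\item $\dim M=p^{|C|}\dim L$, and $A_i^M=A_i^L\prod_{c\in C_i}(u-w_c)$ with $\wp(w_c)=c$.
\item Each joint eigenspace of the $w_c$ is a copy of $L$. On it, $e_i^\Sigma[\chi]$, $f_i^\Sigma[\chi]$ and $h_i$ act as $e_i^L[\eta\chi]$, $f_i^L[\chi]$ and $\eta h_i^L$, for a monic scalar function $\eta$ with zeros and poles only over $C$.
\item If $M$ is a $Y$-module, then
\[
e_i(u)^p=\sum_{c\in C_i}\frac{y_c}{t-c},\qquad
f_i(u)^p=\sum_{c\in C_i}\frac{y'_c}{t-c},\qquad
y_cy_c'=-\bigl((t-c)^2Nh_i\bigr)\big|_{t=c}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:split} to the points of $C$ in turn. For $c\in C_i$ put $\beta_c=e_i^{\{c\}}[1]$ and $y_c=\beta_c^p$, computed in $M$. When $c$ is added, the operator $\beta_{c'}$ of an earlier point $c'\in C_j$ becomes $\beta_{c'}\eta_j(w_{c'}-w_c)$. So its $p$-th power is multiplied by the nonzero constant $(c'-c)^{-a_{ij}}$. Hence the $y_c$ can serve as the parameters, and we obtain the bijection with (1) and (2).

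For (3), write $e_i=e'+e''$ with $e'=e_i^{\{c\}}$. By Lemma~\ref{lem:central}, $e_i(u)^p$ commutes with $w_c$. The mixed terms in $(e'+e'')^p$ have nonzero eigenvalues under $\ad w_c$, so they cancel. The principal part of $e_i(u)^p$ at $c$ is thus
\[
\bigl(\beta_c(u-w_c)^{-1}\bigr)^p=y_c/(t-c).
\]
In the same way $y_c'=\gamma^p$, where $\gamma$ is as in the last proof. The formula $\gamma=-h_i(w)\beta^{-1}$ of that proof and $N\eta_i=t^{-2}$ give the value of $y_cy_c'$.
\end{proof}

\section{Rational loops}\label{sec:loops}

\subsection{Gauss coordinates}

Let $G_1$ be the kernel of $G(\kk[[t^{-1}]])\to G$, and define $U_1^\pm$ likewise. We write $\kk[G_1]$ for the union of the coordinate rings of the jet groups of $G_1$. Every $g\in G_1$ has a Gauss decomposition $g=g_-g_0g_+$ with $g_\pm\in U_1^\pm$ and $g_0\in T(\kk[[t^{-1}]])$. It is rational if and only if its three factors are. Let $\se_i(g)$ and $\sff_i(g)$ be the coordinates of $g_+$ and $g_-$ along $\pm\alpha_i$, and put $\sh_i(g)=\alpha_i(g_0)^{-1}$.

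Let $V_i$ be the irreducible module of highest weight $\omega_i$ for the simply connected cover of $G$. Let $v_i$ be a highest vector and $v_i^*$ its coordinate functional. A rational loop $g$ defines a point of $\mathbb P(\End V_i)$ over $\kk(t)$. This point has a unique representative $\sM_i(t)\in(\End V_i)[t]$ that is monic and has coprime entries. Put
\[
\sA_i(g)=\langle v_i^*,\sM_i(t)v_i\rangle .
\]
This is a monic polynomial. We omit $g$ from the notation when it is fixed.

\begin{lemma}\label{lem:minors}
For a rational loop $g$,
\begin{equation}\label{eq:minors}
\sh_i=\pi_i\prod_j\sA_j^{-a_{ji}},\qquad\delta(g)=\sum_i\deg\sA_i .
\end{equation}
Moreover, $\sA_i\se_i$, $\sA_i\sff_i$ and $\sA_i(\se_i\sff_i+\sh_i)$ are polynomials.
\end{lemma}

\begin{proof}
Lift $g$ to a point $\tilde g$ of the simply connected cover over a finite extension of $\kk(t)$, and write $\sM_j=s_j\tilde g$ with $s_j$ a scalar. Then $\sA_j=s_j\omega_j(\tilde g_0)$, so $\sh_i\prod_j\sA_j^{a_{ji}}=\prod_js_j^{a_{ji}}$. Extend the valuation at $c$ to this field. The least valuation of an entry of $\tilde g$ on $V_j$ is $-\langle\lambda_c,\omega_j\rangle$, so $s_j$ has valuation $\langle\lambda_c,\omega_j\rangle$. The monic rational function $\prod_js_j^{a_{ji}}$ thus has order $\langle\lambda_c,\alpha_i\rangle$ at each $c$, and it equals $\pi_i$. Comparing degrees gives $\sum_c\lambda_c=\sum_j(\deg\sA_j)\alpha_j^\vee$, and hence the formula for $\delta(g)$. The last three functions are $\langle v_i^*,\sM_iF_iv_i\rangle$, $\langle v_i^*,E_i\sM_iv_i\rangle$ and $\langle v_i^*,E_i\sM_iF_iv_i\rangle$.
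\end{proof}

Call a rational loop \emph{generic} if $\prod_i\sA_i$ has only simple zeros and is coprime to $\prod_i\pi_i$. We then write $C_i$ for the set of zeros of $\sA_i$, and $C=\bigsqcup_iC_i$, so that $|C|=\delta(g)$. For a finite set $\Sigma\subset\kk$, the loop is \emph{$\Sigma$-generic} if in addition $C\cap\Sigma=\emptyset$.

\begin{lemma}\label{lem:generic}
If $g$ is generic, then $g_\pm$ are regular outside $C$, and for $c\in C_i$,
\[
g_+\in\bx_i^+(\se_i)\,U^+(\cO_c),\qquad g_-\in U^-(\cO_c)\,\bx_i^-(\sff_i).
\]
There are nonzero scalars $y_c=y_c(g)$ and $y_c'$ such that
\[
\se_i=\sum_{c\in C_i}\frac{y_c}{t-c},\qquad
\sff_i=\sum_{c\in C_i}\frac{y'_c}{t-c},\qquad
y_cy_c'=-\bigl((t-c)^2\sh_i\bigr)\big|_{t=c}.
\]
For any rational loop, $g_\pm$ are regular wherever no $\sA_i$ vanishes.
\end{lemma}

\begin{proof}
If no $\sA_i$ vanishes at $c$, then each $g_-v_i=\sM_iv_i/\sA_i$ is regular at $c$ and has $v_i$-coordinate $1$. The point $g_-B^+$ of the flag variety extends over $c$ by properness, and its value lies in the open cell. So $g_-$ is regular at $c$, and similarly so is $g_+$.

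Let $g$ be generic and $c\in C_i$. Then $g\in G(\cO_c)$ and $\sA_j(c)\ne0$ for $j\ne i$. Hence $g(c)$ lies in $B^-B^+\cup B^-s_iB^+$. This open set is the product variety $U_{(i)}^-L_{(i)}U_{(i)}^+$, where $L_{(i)}$ is the Levi subgroup with roots $\pm\alpha_i$ and $U^\pm_{(i)}$ are the corresponding unipotent radicals. Decomposing $g$ in this way over $\cO_c$ gives the two inclusions. The remaining formulas follow from Lemma~\ref{lem:minors}, since $\sh_i$ has a pole of order exactly two at $c$.
\end{proof}

\subsection{Moving a loop to generic position}

Let $\theta\colon G\to G$ be the bijective homomorphism with $\theta(\bx_i^\pm(a))=\bx_i^\mp(a^p)$. It is the composite of the Frobenius map and a Chevalley involution. For $\sigma\in G$ and $g\in G_1$, put
\[
g^\sigma=\theta(\sigma)^{-1}g\,\theta(\sigma).
\]

Induction along a central series of $U^\pm$ gives two standard facts. First, there are unique factorizations
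\[
U^+(\kk((t^{-1})))=U_1^+\cdot U^+(\kk[t]),\qquad U^-(\kk((t^{-1})))=U^-(\kk[t])\cdot U_1^- ,
\]
given by polynomial formulas. We write $[n]$ for the factor of $n$ in $U_1^\pm$. Second, by partial fractions, a rational element $n\in U_1^+$ is determined by the cosets $nU^+(\cO_c)$, and any family of cosets, almost all trivial, occurs. The same holds for $U_1^-$ and the cosets $U^-(\cO_c)n$.

For $0\ne\phi\in\kk[u]$, let $\nu=\nu_\phi\in T(\kk(t))$ be defined by $\alpha_i(\nu)=N\phi$ for all $i$.

\begin{lemma}\label{lem:looptwist}
On the set of rational loops $g$ with $g_\pm$ regular at the zeros of $N\phi$, there is a unique bijection $g\mapsto g^\phi$ such that
\[
(g^\phi)_0=g_0,\qquad (g^\phi)_+=[\nu g_+\nu^{-1}],\qquad g_-=[\nu^{-1}(g^\phi)_-\nu].
\]
These equations determine $g^\phi$ within this set. The loops $g$ and $g^\phi$ have the same $\pi_i$ and $\sA_i$.
\end{lemma}

\begin{proof}
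Since $N\phi$ is a polynomial, the last two equations impose no condition on the cosets at its zeros. At any other point $c$ they say
\[
(g^\phi)_+\in\nu g_+\nu^{-1}U^+(\cO_c),\qquad (g^\phi)_-\in U^-(\cO_c)\,\nu g_-\nu^{-1}.
\]
This gives existence, uniqueness and bijectivity. At such a point $\nu\in T(\cO_c)$ and $g^\phi\in G(\cO_c)\nu g\nu^{-1}G(\cO_c)$. At a zero of $N\phi$, both loops lie in $G(\cO_c)g_0G(\cO_c)$. So they have the same $\pi_i$, and then the same $\sA_i$ by \eqref{eq:minors}.
\end{proof}

Let $g$ be a rational loop and $\Sigma\subset\kk$ a finite set. For $\bs=(\sigma,a,\sigma')\in G\times\kk\times G$, put $\phi=1+au$, so that $N\phi=1-a^{p-1}+a^pt$. We call $\bs$ \emph{admissible} for $(g,\Sigma)$ if $N\phi$ has no zero in $\Sigma$ and is coprime to all $\sA_i(g^\sigma)$, and the loop
\[
g^{\bs}=((g^\sigma)^\phi)^{\sigma'}
\]
is $\Sigma$-generic. Note that $\pi_i(g^{\bs})=\pi_i(g)$.

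\begin{proposition}\label{prop:move}
For every rational loop $g$ and finite set $\Sigma$, there is an admissible triple. Moreover, the $\Sigma$-generic loops are Zariski dense in $G_1$.
\end{proposition}

\begin{proof}
Suppose first that $dg/dt\ne0$. We show that a general conjugate $x^{-1}gx$ is $\Sigma$-generic. The zeros of $\sA_i(x^{-1}gx)$ depend only on the image of $x$ in $X=G/B^-\times G/B^+$, and the map $G\to X$ is dominant. For $c\in\kk$, let $X_{i,c}\subset X$ be the zero scheme of the section
\[
(x_1,x_2)\longmapsto\langle v_i^*,x_1^{-1}\sM_i(c)x_2v_i\rangle
\]
of a line bundle. As $V_i$ is irreducible, a nonzero matrix gives a nonzero section. So a general point of $X$ avoids the finitely many $X_{i,c}$ for which $c$ lies in $\Sigma$, or is a zero of $\prod_j\pi_j$ or of $dg/dt$.

For any other $c$ we have $g(c)\in G$. Then $X_{i,c}$ is the reduced irreducible divisor defined by $x_1^{-1}g(c)x_2\in\overline{B^-s_iB^+}$, and these divisors are distinct for distinct $i$. If the section given by the derivative $\sM_i'(c)$ vanished on $X_{i,c}$, it would be proportional to the first section, and so $\sM_i'(c)\in\kk\,\sM_i(c)$. This is impossible, since $dg/dt\ne0$ at $c$ and $\fg$ embeds in $\mathfrak{pgl}(V_i)$. Hence the locus where $c$ is a multiple zero of $\prod_i\sA_i$ has codimension at least two in $X$. As $c$ varies in a curve, these loci lie in a proper closed subset. This proves our claim.

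Every jet in $G_1$ is the jet of a rational loop with $dg/dt\ne0$, as one sees by taking Gauss coordinates that are suitable polynomials in $t^{-1}$. Such a loop lies in the closure of its $\Sigma$-generic conjugates. This proves the density.

The loop $1$ is $\Sigma$-generic, so let $g\ne1$. The conjugates of $F_i$ span $\fg$. Pairing them with the first nonzero Taylor coefficient of $g$ at infinity, we find $\sigma$ with $\se=\se_i(g^\sigma)\ne0$. For almost all $a$, the polynomial $N\phi$ satisfies the required coprimality conditions, and $\se_i((g^\sigma)^\phi)$ differs from $N\phi\cdot\se$ by a constant. Its derivative is $(1-a^{p-1})\se'+a^p(t\se)'$. Since $\se'$ and $(t\se)'$ cannot both vanish, this is nonzero for almost all $a$. The first part of the proof now provides $\sigma'$.
\end{proof}

\section{The center and central characters}\label{sec:center}

\subsection{The center}

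Let $g$ be a generic loop, and let $Q=(Q_i)$ be monic polynomials with $NQ_i=\pi_i$. The one dimensional module $L(Q)$ is the only simple $Q$-truncated module with all $A_i=1$. Using Corollary~\ref{cor:split} and Lemma~\ref{lem:generic}, define
\[
W(g,Q)=M(y(g),L(Q)).
\]
On this module $NA_i=\sA_i(g)$, so $Nh_i=\sh_i(g)$ by \eqref{eq:minors}. In particular its shift is zero, and it is a simple $Y$-module. Comparing Corollary~\ref{cor:split}(3) with Lemma~\ref{lem:generic}, we see that on $W(g,Q)$,
\begin{equation}\label{eq:simpleroots}
e_i(u)^p=\se_i(g),\qquad f_i(u)^p=\sff_i(g),\qquad Nh_i=\sh_i(g).
\end{equation}

\begin{lemma}\label{lem:Wtwist}
Let $g$ be generic. If $\sigma=\bx_i^\pm(a)$ and $g^\sigma$ is generic, then $W(g,Q)^\sigma\simeq W(g^\sigma,Q)$. If $\phi\in\kk[u]$ and $N\phi$ has no zero in $C$, then $W(g,Q)^\phi\simeq W(g^\phi,Q)$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:split}, $W(g,Q)$ is determined among simple $Q$-truncated $Y$-modules by the $NA_j$ together with, for each $j$, either $e_j(u)^p$ or $f_j(u)^p$. Let $\sigma=\bx_i^+(a)$. By Lemma~\ref{lem:central}, the twist by $\sigma$ multiplies $NA_j$ by $1+\delta_{ij}a^pe_i(u)^p$. It fixes $e_i(u)^pNA_i$, and it fixes $f_j(u)$ for $j\ne i$.

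On the other side, $\sM_j$ is replaced by $\bx_i^-(-a^p)\sM_j\bx_i^-(a^p)$. The matrix coefficients in the proof of Lemma~\ref{lem:minors} show that this multiplies $\sA_j$ by $1+\delta_{ij}a^p\se_i$. It fixes $\se_i\sA_i$, and it fixes $\sff_j\sA_j$ for $j\ne i$. Hence the two modules agree. The case $\sigma=\bx_i^-(a)$ is symmetric.

The twist by $\phi$ fixes the $A_j$ and replaces $\beta_c$ by $\beta_c\phi(w_c)$. So it multiplies $y_c$ by $N\phi(c)$, as does the passage from $g$ to $g^\phi$.
\end{proof}

Let $Z$ be the center of $Y$, and put $Z^>=Z\cap Y^>$ and $Z^<=Z\cap Y^<$.

\begin{theorem}\label{thm:center}
There is a unique isomorphism $Z\xrightarrow{\sim}\kk[G_1]$, $\zeta\mapsto\hat\zeta$, such that $\zeta$ acts on every $W(g,Q)$ by $\hat\zeta(g)$. It satisfies $\widehat{\sigma\zeta}(g)=\hat\zeta(g^\sigma)$, and it sends $e_i(u)^p$, $f_i(u)^p$, $Nh_i$ to $\se_i$, $\sff_i$, $\sh_i$. It maps $Z^>$ and $Z^<$ onto the regular functions of $g_+$ and of $g_-$, respectively.
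\end{theorem}

\begin{proof}
Let $Z'\subseteq Z$ consist of those $\zeta$ for which such a function $\hat\zeta$ exists. The function is unique by Proposition~\ref{prop:move}, so $\zeta\mapsto\hat\zeta$ is a homomorphism on the algebra $Z'$. By \eqref{eq:simpleroots}, $Z'$ contains the coefficients of the three series.

Fix $\zeta\in Z'$ and a generic $g$. Let $\sigma=\bx_{i_1}^\pm(a_1)\cdots\bx_{i_m}^\pm(a_m)$, with any fixed signs. For $(a_l)$ in an open neighborhood of $0$, the twists of $g$ by all initial subproducts are generic. There $\sigma\zeta$ acts on $W(g,Q)$ by $\hat\zeta(g^\sigma)$, by Lemma~\ref{lem:Wtwist}. Both scalars are polynomials in $(a_l)$, so they agree everywhere. Hence $Z'$ is $G$-stable and the equivariance holds on it.

For $X\in\fg$ put $\xi_r(X)=(Xz^r)^p-X^{[p]}z^{pr}$. This element is central in $U(\fg[z])$ and is $p$-semilinear in $X$. We recall, as in \cite{BT}, why the center of $U(\fg[z])$ is the polynomial ring on the $\xi_r(X_b)$, where $(X_b)$ is a basis of $\fg$. Let $P\in S(\fg[z])$ be invariant, and let $n$ exceed all exponents of $z$ in $P$. Then
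\[
\sum_{b,r}[X,X_b]z^{r+n}\,\frac{\partial P}{\partial(X_bz^r)}=0\qquad(X\in\fg).
\]
Since $\fg$ has trivial center, all partial derivatives of $P$ vanish. So $P$ is a polynomial in the $(X_bz^r)^p$, and induction on the PBW degree gives the assertion.

Write $e_i(u)^p=\sum_r\zeta_{i,r}t^{-r-1}$. The coefficient of $u^{-p(r+1)}$ in $e_i(u)^p$ has loop degree $pr$ and symbol $(d_iE_iz^r)^p$. By induction on $r$, the element $\zeta_{i,r}$ has the same symbol, namely $\xi_r(d_iE_i)$.

Let $\theta$ also denote the $p$-semilinear automorphism of $\fg$ exchanging $E_i$ and $F_i$. Say that $\zeta\in Z'$ has \emph{type} $(X,r)$ if the following two conditions hold. First, $\zeta$ has loop degree at most $pr$, and its image in $\gr_{pr}Y$ is $\xi_r(X)$. Second, $\hat\zeta(g)$ depends only on $g$ modulo $t^{-r-2}$, and
\[
\hat\zeta\bigl(g(1+X't^{-r-1})\bigr)=\hat\zeta(g)+(\theta X,X')\qquad(X'\in\fg).
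\]
Then $\zeta_{i,r}$ has type $(d_iE_i,r)$. If $\zeta,\zeta_1$ have types $(X,r),(X_1,r)$, then $\sigma\zeta$ has type $(\sigma X,r)$ and $a^p\zeta+\zeta_1$ has type $(aX+X_1,r)$. As $\fg$ is a simple $G$-module, there are elements of every type $(X_b,r)$. By the first condition they freely generate $Z$. By the second condition and induction on $r$, their images freely generate $\kk[G_1]$. So $Z'=Z$ and the map is an isomorphism.

The $U^+$-translates of the $E_i$ span $\mathfrak n^+$. For $X_b$ in a basis of $\mathfrak n^+$, we may therefore choose the generators among linear combinations of $U^+$-translates of the $\zeta_{i,r}$. They lie in $Y^>$, and their symbols show that they generate $Z^>$. For $\sigma\in U^+$ we have $\theta(\sigma)\in U^-$, so $(g^\sigma)_+$ depends only on $g_+$. Their images are thus functions of $g_+$, and by the second condition they are coordinates on $U_1^+$. The argument for $Z^<$ is symmetric.
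\end{proof}

Thus the central character of a simple $Y$-module is an element of $G_1$.

\subsection{Poles of a central character}

The next lemma uses the degree estimate of \cite[Lemma~7.1]{CHH2}.

\begin{lemma}\label{lem:nilpotent}
Let $M\ne0$ be a $Y^>$-module on which $Z^>$ acts through $n\in U_1^+$. Then $n=1$ if and only if all sufficiently long products of the $e_{i,r}$ vanish on $M$. If $e_j=0$ on $M$ for all $j\ne i$, then $n$ lies in the root subgroup of $\alpha_i$.
\end{lemma}

\begin{proof}
By $T$-equivariance, the coefficients of the coordinate of $g_+$ along a root $\alpha$ correspond to elements of $Z^>$ of weight $p\alpha$. This gives the last assertion. It also shows that $n=1$ if long products vanish, since a nilpotent scalar is zero.

If $n=1$, then all elements of $Z^>$ of nonzero weight act by zero. The quotient of $Y^>$ by these elements is graded by the root lattice, and its associated graded algebra is a quotient of the restricted enveloping algebra of $\mathfrak n^+[z]$. Choose $r_0$ such that the $e_{i,r}$ with $r\leq r_0$ span the same operators on $M$ as all the $e_{i,r}$. A product of $m$ of them acts as a combination of PBW monomials of height $m$ and loop degree at most $mr_0$, with all exponents less than $p$. The number of factors of such a monomial is at least a fixed positive multiple of $m$, and at most $p\dim\mathfrak n^+$ factors have any given loop degree. Its loop degree therefore grows at least quadratically in $m$. For large $m$ there are no such monomials.
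\end{proof}

\begin{lemma}\label{lem:Phi}
For $0\ne\phi\in\kk[u]$, the assignment $e_i[\chi]\mapsto e_i[\phi\chi]$ defines an endomorphism $\Phi$ of $Y^>$. It preserves $Z^>$ and induces the map $n\mapsto[\nu n\nu^{-1}]$ on $U_1^+$. Symmetrically, $f_i[\chi]\mapsto f_i[\phi\chi]$ induces $n\mapsto[\nu^{-1}n\nu]$ on $U_1^-$.
\end{lemma}

\begin{proof}
Put $\phi_\epsilon=1+\epsilon(\phi-1)$. The defining relations show that
\[
e_i[\chi]\mapsto e_i[\phi_\epsilon\chi],\qquad f_i[\chi]\mapsto f_i[\phi_\epsilon^{-1}\chi],\qquad h_i\mapsto h_i
\]
is an automorphism of $Y[[\epsilon]]$. It maps $Y^>$ into $Y^>[\epsilon]$, and hence $Z^>$ into $Z^>[\epsilon]$. Setting $\epsilon=1$ gives $\Phi$. For $\zeta\in Z^>$, Lemma~\ref{lem:Wtwist} gives $\widehat{\Phi\zeta}(g_+)=\hat\zeta([\nu g_+\nu^{-1}])$ for every generic $g$ such that $N\phi$ has no zero in $C$. These loops are dense by Proposition~\ref{prop:move}.
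\end{proof}

\begin{proposition}\label{prop:poles}
Let $M$ be a simple $Y$-module with central character $g$.
\begin{enumerate}
\item The loop $g$ is rational.
\item The factor $g_\pm$ is regular on a finite set $\Sigma$ if and only if the family $((x_j^\pm)^\Sigma)_{j\in I}$ is nilpotent.
\item If $e_j,f_j$ have no poles over $c$ for all $j\ne i$, then $g_+\in\bx_i^+(\se_i)U^+(\cO_c)$ and $g_-\in U^-(\cO_c)\bx_i^-(\sff_i)$.
\item The module $M^\sigma$ has central character $g^\sigma$. If $\phi\in\kk[u]$ and no $x_j^\pm$ has a pole over a zero of $N\phi$, then $M^\phi$ has central character $g^\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry we need only discuss $g_+$. By Lemma~\ref{lem:Phi}, $Z^>$ acts on the pullback $\Phi^*M$ through $n=[\nu g_+\nu^{-1}]$. Choose $\phi\ne0$ with $e_j[\phi\chi]=0$ for all $j,\chi$. Then $n=1$, so $\nu g_+\nu^{-1}$ is polynomial and $g_+$ is rational. The functions $\sh_i(g)=Nh_i$ are rational as well. This proves (1).

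Given $\Sigma$, take $\phi=P(\wp(u))$, where the polynomial $P$ has no zero in $\Sigma$. We require $P$ to vanish to high order at every other point that is a pole of $g_+$ or over which some $e_j$ has a pole. Then the operators $e_j[\phi\chi]$ span the same space as the $e_j^\Sigma[\chi]$. The element $n$ is regular outside $\Sigma$. For $c\in\Sigma$ we have $\nu\in T(\cO_c)$ and $g_+\in\nu^{-1}n\nu\,U^+(\cO_c)$. Now Lemma~\ref{lem:nilpotent} gives (2). With $\Sigma=\{c\}$ it gives (3), after comparing coordinates along $\alpha_i$.

The first part of (4) is in Theorem~\ref{thm:center}. For the second, let $g'$ be the central character of $M^\phi$. Then $g'_0=g_0$, and $g_\pm,g'_\pm$ are regular at the zeros of $N\phi$ by (2). Lemma~\ref{lem:Phi} gives $g'_+=[\nu g_+\nu^{-1}]$ and $g_-=[\nu^{-1}g'_-\nu]$. So $g'=g^\phi$.
\end{proof}

\section{Classification of the simple modules}\label{sec:classification}

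\subsection{Generic central characters}

Let $g$ be a rational loop. Call a finite set $\Sigma$ \emph{large} for $(g,\kappa)$ if it contains the zeros of the $\pi_i$, and all zeros and poles of the $\kappa_i$ lie over it. Let $M$ be a simple $\kappa$-truncated $Y$-module with central character $g$. Comparing $Nh_i=\sh_i(g)$ with \eqref{eq:minors}, we find
\begin{equation}\label{eq:q}
NA_i=q_i\,\sA_i(g),\qquad\text{where}\qquad\prod_jq_j^{a_{ji}}=N\kappa_i/\pi_i .
\end{equation}
The monic rational functions $q_i$ are determined by $\kappa$ and the $\pi_i$. Their zeros and poles lie in any large $\Sigma$. In particular, by Lemma~\ref{lem:truncation}, the poles of $e_i,f_i$ lie over $\Sigma$ or over zeros of $\sA_i(g)$.

\begin{proposition}\label{prop:genericcase}
Let $\Sigma$ be large for $(g,\kappa)$, and let $g$ be $\Sigma$-generic. The simple $\kappa$-truncated $Y$-modules with central character $g$ are exactly the modules $M(y(g),L(\psi))$, where $\psi\in\Psi(g)$ and $L(\psi)$ is $\kappa$-truncated.
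\end{proposition}

\begin{proof}
Let $M$ be such a module. By \eqref{eq:q} and Corollary~\ref{cor:split}, $M=M(y,L)$, where $NA_i=q_i$ on $L$. Hence $Nh_i=\pi_i$ on $L$. Since $e_i(u)^p=\se_i(g)$ on $M$, we have $y=y(g)$. The factors $g_\pm$ are regular on $\Sigma$, so the families $(e_i^\Sigma)$ and $(f_i^\Sigma)$ are nilpotent by Proposition~\ref{prop:poles}(2). By Corollary~\ref{cor:split}(2), $L$ is diagonal. Thus $L=L(\psi)$ with $N\psi_i=\pi_i$.

Conversely, let $\psi$ be as stated. On $L(\psi)$ we have $\prod_j(NA_j)^{a_{ji}}=N\kappa_i/\pi_i$, so the zeros of the $NA_j$ lie in $\Sigma$, and $M=M(y(g),L(\psi))$ is defined. On it $Nh_i=\sh_i(g)$. So $M$ is a simple $Y$-module, and its central character $g'$ satisfies $g_0'=g_0$. Corollary~\ref{cor:split}(3) and Lemma~\ref{lem:generic} give $\se_i(g')=\se_i(g)$ and $\sff_i(g')=\sff_i(g)$. Since $L(\psi)$ is diagonal, Proposition~\ref{prop:poles}(2) shows that $g'_\pm$ are regular outside $C$. By Proposition~\ref{prop:poles}(3) and Lemma~\ref{lem:generic}, they define the same cosets as $g_\pm$ at each point of $C$. Hence $g'=g$.
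\end{proof}

\subsection{Arbitrary central characters}

Let $M$ be any simple $Y$-module, with central character $g$. Choose $\kappa$ such that $M$ is $\kappa$-truncated, a large set $\Sigma$, and a triple $\bs=(\sigma,a,\sigma')$ admissible for $(g,\Sigma)$. By \eqref{eq:q}, the twist
\[
M^{\bs}=((M^\sigma)^\phi)^{\sigma'},\qquad\phi=1+au,
\]
is defined. It is simple and $\kappa$-truncated, and it has central character $g^{\bs}$ by Proposition~\ref{prop:poles}(4). So Proposition~\ref{prop:genericcase} gives
\begin{equation}\label{eq:label}
M^{\bs}\simeq M(y(g^{\bs}),L(\psi))
\end{equation}
for a unique $\psi\in\Psi(g^{\bs})=\Psi(g)$.

\begin{lemma}\label{lem:label}
The tuple $\psi$ in \eqref{eq:label} depends only on $M$.
\end{lemma}

\begin{proof}
First fix $\kappa$ and $\Sigma$. The conditions on $N\phi$ define an open subset of $G\times\kk\times G$. On this subset each element of $Y$ acts on $M^{\bs}$ by a matrix that is regular in $\bs$. Indeed, $G$ acts rationally, and on $M^\sigma$ we may replace $\phi^{-1}$ by the inverse of $\phi$ modulo the monic polynomial $\prod_iNA_i$. By \eqref{eq:q}, the monic polynomials $\sA_i(g^{\bs})$ are then regular in $\bs$. So the set $\mathcal S$ of admissible triples is open, and hence irreducible.

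The eigenvalues of the $A_i$ on the highest vector of $L(\psi)$ are monic polynomials $P_i$ with $NP_i=q_i$, and $\psi_i=\kappa_i\Pi_i(P)$. There are only finitely many such tuples $P$. For each of them, let $\mathcal S_P$ be the set of $\bs\in\mathcal S$ for which some $0\ne v\in M^{\bs}$ satisfies, for all $i$ and $\chi$,
\[
e_i\bigl[\sA_i(g^{\bs})(\wp(z))\,\chi\bigr]v=0,\qquad A_i(u)v\equiv0\pmod{P_i(u)} .
\]
These equations are linear in $v$ and regular in $\bs$, so $\mathcal S_P$ is closed.

The poles of $e_i$ over $C_i$ are simple, so the first equation says that $e_i^\Sigma v=0$. The factor $\prod_{c\in C_i}(u-w_c)$ of $A_i$ is invertible modulo $P_i$, and $A_i^L$ is monic of the same degree as $P_i$. So the second equation says that $A_i^Lv=P_iv$. By Corollary~\ref{cor:split}(2), $\bs\in\mathcal S_P$ if and only if $P$ is the tuple of eigenvalues on the highest vector of $L(\psi)$. Thus $\mathcal S$ is the disjoint union of the closed sets $\mathcal S_P$, and only one of them is nonempty.

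It remains to compare two choices of $(\kappa,\Sigma)$. We may replace both sets by their union, since this only shrinks $\mathcal S$. Let $v\in M^{\bs}$ be a common eigenvector of the $h_i$ killed by the $e_i^\Sigma$. By Corollary~\ref{cor:split}(2), $\psi_i$ is obtained from the eigenvalue of $h_i$ on $v$ by keeping the zeros and poles over $\Sigma$. This description does not involve $\kappa$.
\end{proof}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:p}. The assignment $M\mapsto(g,\psi)$, where $g$ is the central character and $\psi$ is given by \eqref{eq:label}, is a bijection from the isomorphism classes of finite dimensional simple $Y$-modules to the pairs consisting of a rational loop $g$ and a tuple $\psi\in\Psi(g)$. The module $L(g,\psi)$ corresponding to $(g,\psi)$ satisfies
\[
\dim L(g,\psi)=p^{\delta(g)}\dim L(\psi).
\]
\end{theorem}

\begin{proof}
The assignment is well defined by Proposition~\ref{prop:poles}(1) and Lemma~\ref{lem:label}. The dimension formula follows from \eqref{eq:label} and Corollary~\ref{cor:split}(1), since $|C|=\delta(g^{\bs})=\delta(g)$.

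Suppose that $M_1$ and $M_2$ give the same pair. Choose one set $\Sigma$ that is large for both, and an admissible $\bs$. Then $M_1^{\bs}\simeq M_2^{\bs}$ by \eqref{eq:label}. Undoing the twists gives $M_1\simeq M_2$.

Let $(g,\psi)$ be given. The module $L(\psi)$ exists by Proposition~\ref{prop:diagonal}, and it is $\kappa$-truncated for some $\kappa$ by Lemma~\ref{lem:truncation}. Choose a large $\Sigma$ and an admissible $\bs=(\sigma,a,\sigma')$. By Proposition~\ref{prop:genericcase}, $M(y(g^{\bs}),L(\psi))$ has central character $g^{\bs}$. Its twist $M'$ by the inverse of $\sigma'$ has central character $(g^\sigma)^\phi$, a loop with the same $\sA_i$ as $g^\sigma$. By \eqref{eq:q}, the currents of $M'$ have no poles over the zeros of $N\phi$. So $M'=(M'')^\phi$ for a simple module $M''$. By Proposition~\ref{prop:poles}(4) and Lemma~\ref{lem:looptwist}, $M''$ has central character $g^\sigma$. The twist of $M''$ by $\sigma^{-1}$ gives the pair $(g,\psi)$.
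\end{proof}

\subsection{Drinfeld polynomials and minimal dimensions}

\begin{corollary}\label{cor:polynomials}
Let $g$ be a rational loop, and fix monic polynomials $Q_i$ with $NQ_i=\pi_i(g)$. The finite dimensional simple $Y$-modules with central character $g$ are parametrized by tuples $(D_i)_{i\in I}$ of $p$-reduced polynomials, through
\[
\psi_i(u)=Q_i(u)\,\frac{D_i(u+d_i)}{D_i(u)} .
\]
\end{corollary}

\begin{proof}
A tuple $\psi$ lies in $\Psi(g)$ exactly when each $\psi_i/Q_i$ has norm $1$. Apply the bijection \eqref{eq:hilbert} and Theorem~\ref{thm:main}.
\end{proof}

For $g=1$ the triple $(1,0,1)$ is admissible and $C$ is empty, so $L(1,\psi)=L(\psi)$. In the classical types these are the modules of \cite[Theorem~7.7]{CHH2}.

\begin{corollary}\label{cor:KW}
A nonzero finite dimensional $Y$-module with central character $g\in G_1$ exists if and only if $g$ is rational. In that case the dimension of every such module is divisible by $p^{\delta(g)}$. The number of isomorphism classes of such modules of dimension exactly $p^{\delta(g)}$ is
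\[
\prod_{c\in\kk}\ \prod_{i\in I}\binom{\langle\lambda_c,\alpha_i\rangle+p-1}{p-1}.
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the composition factors. A module of dimension $p^{\delta(g)}$ is simple, and by Proposition~\ref{prop:diagonal} it corresponds to a tuple $\psi\in\Psi(g)$ of polynomials. Such a tuple is a choice, for each $i$ and $c$, of a multiset of $\langle\lambda_c,\alpha_i\rangle$ elements among the $p$ points over $c$.
\end{proof}

\begin{remark*}
Let $G=PGL_n$, and let $g$ be the class of $t+X$, where $X$ is nilpotent with Jordan blocks of sizes $m_1\geq m_2\geq\cdots$. The elementary divisors of $t+X$ are the $t^{m_l}$. Hence
\[
2\delta(g)=\sum_l(n+1-2l)m_l=n^2-\sum_l(2l-1)m_l ,
\]
which is the dimension of the conjugacy class of $X$. On these loops the exponent in Corollary~\ref{cor:KW} is therefore the one in the conjecture of Weisfeiler and Kac.
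\end{remark*}

\end{document}
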